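\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\TF}{{\rm TF}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Self-generated magnetic fields in relativistic molecules beyond the Scott correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a neutral molecule of total nuclear charge $Z$ whose electrons have the relativistic Pauli kinetic energy and generate a classical magnetic field. For all couplings $Z_k\alpha\le 2/\pi$, the critical one included, we prove that the field lowers the ground state energy by at most $CZ\log^4Z$. The bounds known so far were $o(Z^2)$ at the critical coupling and slightly better than $Z^{5/3}$ below it. We also prove the lower bound with Dirac's exchange term for critical atoms. Combined with Ivrii's non-magnetic estimates, these results give the magnetic Scott correction with remainder $O(Z^{5/3})$ and, for atoms, the full term of order $Z^{5/3}$, uniformly up to the critical coupling. The comparison of the two energies uses no semiclassical analysis. It rests on replacing the magnetic field by a random gas of vortex rings.
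\end{abstract}

\section{Introduction and results}

We work in the model of Erd\H os, Fournais and Solovej \cite{EFS}. There are $M$ static nuclei with charges ${\bf Z}=(Z_1,\dots,Z_M)$, $Z_k>0$, at the points ${\bf R}=(R_1,\dots,R_M)$, and $N=Z:=\sum_kZ_k$ electrons. In atomic units, with fine structure constant $\alpha$, each electron has the kinetic energy
\[
\cT^{(\alpha)}(A)=\sqrt{\alpha^{-2}T(A)+\alpha^{-4}}-\alpha^{-2}.
\]
Here $T(A)$ is either the Pauli operator $[\sigma\cdot(-i\nabla+A)]^2$ or the Schr\"odinger operator $(-i\nabla+A)^2$ on $L^2(\R^3,\C^2)$. All results hold for both choices. A vector potential is {\it admissible} if $A\in L^6$, $\nabla\otimes A\in L^2$ and $\nabla\cdot A=0$. Its field $B=\nabla\times A$ then satisfies $\|B\|_2=\|\nabla\otimes A\|_2$. The Hamiltonian is
\begin{equation}
H(A)=\sum_{j=1}^N\big(\cT_j^{(\alpha)}(A)-V(x_j)\big)+\sum_{i<j}\frac1{|x_i-x_j|},
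\qquad V(x)=\sum_{k=1}^M\frac{Z_k}{|x-R_k|}.
\end{equation}
By a {\it state} we mean a normalized $\Psi\in\bigwedge^NL^2(\R^3,\C^2)$ of Sobolev class $H^{1/2}$, which is the form domain of the kinetic energy for every admissible $A$. Let $E_0({\bf Z},{\bf R},\alpha,A)$ be the infimum of $\langle\Psi,H(A)\Psi\rangle$ over all states. The energy with a self-generated field is
\begin{equation}\label{Eself}
E_0({\bf Z},{\bf R},\alpha)=\inf_{A\text{ admissible}}\Big\{E_0({\bf Z},{\bf R},\alpha,A)+\frac1{8\pi\alpha^2}\int|B|^2\Big\}.
\end{equation}
It equals $-\infty$ if some $Z_k\alpha$ exceeds the {\it critical coupling} $2/\pi$.

We first recall what is known {\it without magnetic field}. Let $\rho^\TF$ and $V^\TF=V-\rho^\TF*|x|^{-1}$ be the Thomas-Fermi density and potential, and put $D(f)=\frac12\iint f(x)f(y)|x-y|^{-1}dxdy$. For an atom, Dirac's exchange term is $-c_DZ^{5/3}$, where
\begin{equation}\label{cD}
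c_DZ^{5/3}:=\frac34\Big(\frac3\pi\Big)^{1/3}\int(\rho^\TF)^{4/3}.
\end{equation}

\begin{theorem}[Non-magnetic asymptotics \cite{SSS,Iv1}]\label{thm:known}
Fix ${\bf z}=(z_1,\dots,z_M)$ with $z_k>0$, $\sum_kz_k=1$, and distinct points ${\bf r}=(r_1,\dots,r_M)$. Let ${\bf Z}=Z{\bf z}$, ${\bf R}=Z^{-1/3}{\bf r}$, and let $Z\to\infty$ with $\max_kZ_k\alpha\le2/\pi$.

{\rm(i)} There is a universal continuous function $S_2$ on $[0,2/\pi]$ such that
\[
E_0({\bf Z},{\bf R},\alpha,0)=Z^{7/3}E^\TF({\bf z},{\bf r})+2\sum_kZ_k^2S_2(Z_k\alpha)+O(Z^{2-1/30}).
\]

{\rm(ii)} The remainder in {\rm(i)} is $O(Z^{5/3})$.

{\rm(iii)} For $M=1$ there are constants $c_S,c_R\in\R$ and $\delta>0$ such that, with
\[
F(Z,\alpha):=Z^{7/3}E^\TF+2Z^2S_2(Z\alpha)+\big(c_S+c_R(Z\alpha)^2\big)Z^{5/3},
\]
one has
\begin{align}
\tr\big[\cT^{(\alpha)}(0)-V^\TF\big]_--D(\rho^\TF)&=F(Z,\alpha)+O(Z^{5/3-\delta}),\label{Ivtrace}\\
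E_0({\bf Z},{\bf R},\alpha,0)&\le F(Z,\alpha)-c_DZ^{5/3}+O(Z^{5/3-\delta}).\label{Ivupper}
\end{align}
\end{theorem}

Here $[a]_-=\min\{a,0\}$. Part (i) is due to Solovej, S\o rensen and Spitzer \cite{SSS}. Parts (ii) and (iii) are due to Ivrii \cite[Theorem 4.1, Proposition 3.10 and Remark 4.2(i)]{Iv1}.\footnote{The Scott functions of \cite{SSS} and \cite{Iv1} agree, since both give the $Z^2$ term of the same atomic energy. The Dirac term of \cite[Section 3.5]{Iv1} is the semiclassical value of the exchange energy. We write it with the standard constant \eqref{cD} and do not use the numerical prefactors printed in \cite{Iv1}.} The constant $c_S$ gives Schwinger's correction, established for non-relativistic atoms by Fefferman and Seco \cite{FS}, and $c_R$ gives a relativistic correction. The lower bound matching \eqref{Ivupper} is proved in \cite{Iv1} only for $Z\alpha\le2/\pi-\epsilon$; see Remarks 2.5 and 4.5 there.

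{\it With a self-generated field}, the main theorem of \cite{EFS} gives the two terms in (i) with remainder $o(Z^2)$, provided that $\max_kZ_k\alpha\le\kappa_0<2/\pi$. It has been improved in two directions. Ivrii \cite{Iv2} reached the terms of order $Z^{5/3}$, still for subcritical coupling. Bley and Fournais \cite{BF} reached the critical coupling, still with remainder $o(Z^2)$. These works expand the magnetic energy, so they bound the effect of the field by the remainder of the expansion. Two questions remain.
\begin{enumerate}
\item (Size of the magnetic effect)\\ Can the two energies be compared more accurately than either can be computed?
\item (Critical coupling)\\ Does the expansion to order $Z^{5/3}$ persist at $Z\alpha=2/\pi$?
\end{enumerate}
Our main theorem answers the first question.

\begin{theorem}[Energy gained from the field]\label{thm:main}
There are $\alpha_0,C>0$, depending only on $M$, with the following property. Suppose that $\alpha\le\alpha_0$ and
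\begin{equation}\label{hyp}
\max_kZ_k\alpha\le\frac2\pi,\qquad \min_{k\ne l}|R_k-R_l|\ge4\alpha .
\end{equation}
Then for every admissible $A$,
\begin{equation}\label{mainA}
E_0({\bf Z},{\bf R},\alpha,A)\ge E_0({\bf Z},{\bf R},\alpha,0)-CZ^{3/2}|\log\alpha|^2\|B\|_2-C\alpha^{-4/3}\|B\|_2^2 .
\end{equation}
Consequently,
\begin{equation}\label{mainB}
0\le E_0({\bf Z},{\bf R},\alpha,0)-E_0({\bf Z},{\bf R},\alpha)\le C\alpha^2Z^3|\log\alpha|^4 .
\end{equation}
\end{theorem}

Since $Z\alpha\le2M/\pi$, the right side of \eqref{mainB} is $O(Z\log^4Z)$. Thus the field changes no term of order $Z^s$, $s>1$, in the energy. We do not know whether this bound is optimal. By \eqref{mainA}, the coefficient $(8\pi\alpha^2)^{-1}$ in \eqref{Eself} may be replaced by any $\Lambda\ge2C\alpha^{-4/3}$, and the bound then becomes $O(\Lambda^{-1}Z^3|\log\alpha|^4)$.

For the second question we also need the missing non-magnetic lower bound.

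\begin{theorem}[Exchange term up to the critical coupling]\label{thm:dirac}
Let $M=1$. For large $Z$ and $Z\alpha\le2/\pi$ we have, with a universal constant $C$,
\[
E_0({\bf Z},{\bf R},\alpha,0)\ge\tr\big[\cT^{(\alpha)}(0)-V^\TF\big]_--D(\rho^\TF)-c_DZ^{5/3}-CZ^{5/3-1/140}.
\]
\end{theorem}

\begin{corollary}[Asymptotics with self-generated field]\label{cor}
In the setting of Theorem~\ref{thm:known}, uniformly for $\max_kZ_k\alpha\le2/\pi$,
\begin{equation}\label{cor1}
E_0({\bf Z},{\bf R},\alpha)=Z^{7/3}E^\TF({\bf z},{\bf r})+2\sum_kZ_k^2S_2(Z_k\alpha)+O(Z^{5/3}).
\end{equation}
For $M=1$ there is $\delta'>0$ such that
\begin{equation}\label{cor2}
E_0({\bf Z},{\bf R},\alpha)=Z^{7/3}E^\TF+2Z^2S_2(Z\alpha)+\big(c_S-c_D+c_R(Z\alpha)^2\big)Z^{5/3}+O(Z^{5/3-\delta'}).
\end{equation}
\end{corollary}

\begin{proof}
Condition \eqref{hyp} holds for large $Z$, so by \eqref{mainB} we may set $A=0$. Then \eqref{cor1} is Theorem~\ref{thm:known}(ii). The upper bound in \eqref{cor2} is \eqref{Ivupper}. The lower bound follows from Theorem~\ref{thm:dirac} and \eqref{Ivtrace}.
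\end{proof}

The results of \cite{Iv1} are used only in this corollary. Theorems~\ref{thm:main} and~\ref{thm:dirac} do not depend on them.

\medskip

The proof of Theorem~\ref{thm:main} has two new ingredients. The first is a random function $u$ with $|u|=1$ such that $\bar u\,\cT^{(\alpha)}(0)\,u$ equals $\cT^{(\alpha)}(A)$ on average, up to a potential whose $L^2$ norm is $\|B\|_2$ times logarithms. Multiplying a wave function by $\prod_ju(x_j)$ preserves antisymmetry and all Coulomb energies. The comparison therefore takes place in the many-body problem, and no fraction of the kinetic energy is lost. Removing a current by a phase is the idea of Bloch's theorem \cite{Bo}, and screening a field by vortices at logarithmic cost is familiar from Ginzburg-Landau theory \cite{SaSe}. In our setting the vortices need no cores, because a pure phase vortex is locally in $H^{1/2}$.

The second ingredient is an $L^2$-type bound on the ground state density. Its proof starts from the removal of one electron, as in \cite{HO,L2}. We combine this with a truncation in the manner of De Giorgi and with the Hardy-Lieb-Thirring inequality of \cite{FLS}. The same argument provides the a priori estimate with which the method of Bach \cite{Ba} and Graf and Solovej \cite{GS} yields Theorem~\ref{thm:dirac}.

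\section{Structure of the proof}

Constants $C,c>0$ depend only on $M$. We abbreviate
\[
m=\alpha^{-1},\qquad L=\log m,\qquad b=\|B\|_2,\qquad E(A)=E_0({\bf Z},{\bf R},\alpha,A),
\]
and write $\cT_m(A)=m(\sqrt{T(A)+m^2}-m)$ for the kinetic energy, with $\cT_m=\cT_m(0)$. Note that \eqref{hyp} implies $Z\le Cm$. A {\it density matrix} is an operator $0\le\gamma\le1$ on $L^2(\R^3,\C^2)$ with $\tr(1+\cT_m)\gamma<\infty$. Its density is denoted by $\rho_\gamma$.

\subsection{The kinetic energy}

For $\lambda\ge0$ we have
\begin{equation}\label{subord}
\sqrt{\lambda+1}-1=\int_0^\infty(1-e^{-t\lambda})\,\nu(dt),\qquad\nu(dt)=(4\pi)^{-1/2}t^{-3/2}e^{-t}dt .
\end{equation}
Let $p_t(h)=(4\pi t)^{-3/2}e^{-|h|^2/4t}$, $K=\int p_t\,\nu(dt)$ and $K_m(h)=m^5K(mh)$. Then
\begin{equation}\label{form}
\langle f,\cT_mf\rangle=\frac12\iint K_m(x-y)|f(x)-f(y)|^2dxdy ,
\end{equation}
also for $f$ with values in a Hilbert space. Moreover,
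\begin{equation}\label{moments}
\int K(h)|h|^sdh<\infty\quad\text{for all }s>1,\qquad\int K_m(h)|h|^2dh=3 .
\end{equation}
If finitely many real Lipschitz functions satisfy $\sum_i\chi_i^2=1$, then expanding the squares in \eqref{form} gives the localization estimate
\begin{equation}\label{IMS}
\cT_m\ge\sum_i\chi_i\cT_m\chi_i-\Xi,\qquad\Xi(x)=\frac12\sum_i\int K_m(h)|\chi_i(x+h)-\chi_i(x)|^2dh .
\end{equation}
By \eqref{moments}, $\|\Xi\|_\infty\le\frac32\sum_i\|\nabla\chi_i\|_\infty^2$ and $\|\Xi\|_1\le\frac32\sum_i\|\nabla\chi_i\|_2^2$.

\subsection{Passage to a non-magnetic problem}

The following theorem is proved in Section~\ref{sec:gauge}.

\begin{theorem}[Random gauge]\label{thm:gauge}
There are universal constants $c_0,C>0$ with the following property. Let $m>0$, let $n\ge1$ be an integer, and let $A$ be admissible with $b^2\le c_0m$. Then there are a random measurable function $u:\R^3\to\C$ with $|u|=1$ and a deterministic potential $W\ge0$ with
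\begin{equation}\label{Wbounds}
\|W\|_2\le Cn^{3/2}b,\qquad\|W\|_4\le Cm^{3/4}b,
\end{equation}
such that for all $f\in H^{1/2}(\R^3,\C^2)$,
\begin{equation}\label{gauge}
\Big|\E\langle uf,\cT_muf\rangle-\langle f,\cT_m(A)f\rangle\Big|\le\big\langle f,\big(W+C2^{-n}m^{3/2}b\big)f\big\rangle .
\end{equation}
\end{theorem}

\subsection{Bounds on the density}

We split $V=V_c+V_o$ into a core part and an outer part, where
\[
V_c(x)=\sum_k\frac{Z_k}{|x-R_k|}\one_{\{|x-R_k|<1/m\}} .
\]
Since $V(x)\le Z/\min_k|x-R_k|$ and $\|V_o\|_4\le CZm^{1/4}$, we have for $\mu>0$
\begin{equation}\label{Vint}
\int_{\{V>\mu\}}V^{5/2}\le CZ^3\mu^{-1/2},\qquad m^{-3}\int V_o^4\le C\frac{Z^3}m .
\end{equation}
Set $G(\rho)=\min\{\rho^{5/3},m\rho^{4/3}\}$. The next lemma is essentially the case $A=0$ of \cite[Theorem 2.5]{BF}, which refines \cite[Theorem 2.8]{SSS}. We include its proof in Section~\ref{sec:LT}.

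\begin{lemma}[Lieb-Thirring inequality with critical cores]\label{lem:LT}
Let $m=\alpha^{-1}>0$ and let the real charges $Z_k>0$ and the points $R_k$ satisfy \eqref{hyp}. For every density matrix $\gamma$ and every $0\le U\in L^{5/2}\cap L^4$,
\begin{align}
\tr(\cT_m-V_c-U)\gamma&\ge-C\Big\{\frac{Z^3}m+\int U^{5/2}+m^{-3}\int U^4\Big\},\label{LT1}\\
\tr(\cT_m-V_c)\gamma&\ge c\int G(\rho_\gamma)-C\frac{Z^3}m .\label{LT2}
\end{align}
\end{lemma}

For $0\le W\in L^2\cap L^4$ let $\cE(W)$ be the infimum of $\langle\Psi,(H(0)-\sum_jW(x_j))\Psi\rangle$ over all states. It is finite by \eqref{LT1}, since $V_o$ is bounded. The next theorem is proved in Section~\ref{sec:density}.

\begin{theorem}[Density of approximate ground states]\label{thm:density}
Assume \eqref{hyp} and let $\alpha$ be small, depending on $M$. Let $0\le W\in L^2\cap L^4$ and $\eta>0$. There is a state $\Psi$ with $\langle\Psi,(H(0)-\sum_jW(x_j))\Psi\rangle\le\cE(W)+\eta$ whose one-particle density $\rho$ satisfies
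\begin{equation}\label{dens}
\int\min\{\rho^2,m^2\rho^{4/3}\}\le CY,\qquad Y:=Z^3L+\int W^3+m^{-2}\int W^4 .
\end{equation}
If $W=0$, then also $\int G(\rho)\le CZ^{7/3}$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}

We take $n=\lceil2\log_2m\rceil$, so that $n\le CL$ and $2^{-n}\le m^{-2}$.

\medskip\noindent
{\bf Step 1: Weak fields.} Let $b^2\le c_0m$, and take $u$ and $W$ from Theorem~\ref{thm:gauge}. For a state $\Psi$ put $\Psi_u=\prod_ju(x_j)\,\Psi$. This function is antisymmetric and $|\Psi_u|=|\Psi|$. Apply \eqref{gauge} in each variable, keeping the others fixed. We find that $\Psi_u$ is almost surely a state and that
\[
\E\Big\langle\Psi_u,\Big(H(0)-\sum_jW(x_j)\Big)\Psi_u\Big\rangle\le\langle\Psi,H(A)\Psi\rangle+CZb .
\]
Hence $E(A)\ge\cE(W)-CZb$. With the density $\rho$ from Theorem~\ref{thm:density}, this gives
\begin{equation}\label{step1}
E(A)\ge E(0)-\int W\rho-\eta-CZb .
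\end{equation}
From $\int W^3\le\|W\|_2\|W\|_4^2$, \eqref{Wbounds} and $b^2\le c_0m$ we get
\[
Y\le C\big(Z^3L+L^{3/2}m^2b^2\big)\le CL^{3/2}m^3 .
\]
We use H\"older's inequality separately on $\{\rho\le m^3\}$ and $\{\rho>m^3\}$:
\begin{align*}
\int W\rho&\le CY^{1/2}\|W\|_2+C(Y/m^2)^{3/4}\|W\|_4
\le CY^{1/2}b\,\big(L^{3/2}+(Y/m^3)^{1/4}\big)\\
&\le CL^{3/2}Y^{1/2}b\le CZ^{3/2}L^2b+CL^{9/4}mb^2 .
\end{align*}
Since $L^{9/4}\le Cm^{1/3}$, letting $\eta\to0$ in \eqref{step1} proves \eqref{mainA} in this case.

\medskip\noindent
{\bf Step 2: Strong fields.} Suppose that $m':=b^2/c_0>m$. The function $\sqrt{\lambda+m^2}-m$ decreases in $m$, so
\[
\cT_m(A)-V\ge\frac m{m'}\big(\cT_{m'}(A)-V'\big),\qquad V':=\frac{m'}mV .
\]
The nuclei of $V'$ satisfy \eqref{hyp} with $1/m'$ in place of $\alpha$, and their total charge is at most $Cm'$. Split $V'=V_c'+V_o'$ at radius $1/m'$. Theorem~\ref{thm:gauge} applies with $m'$ and the same $n$. The resulting $W$ satisfies
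\[
\int W^{5/2}\le\|W\|_2^{3/2}\|W\|_4\le CL^{9/4}m'^2,\qquad m'^{-3}\int W^4\le Cm'^2,
\]
and $N2^{-n}m'^{3/2}b\le Cm'^2$. Let $\gamma$ be the one-particle density matrix of a state. We use \eqref{gauge}, and then apply \eqref{LT1} to $u\gamma\bar u$ with $U=W+V_o'\one_{\{V_o'>\mu\}}$. By \eqref{Vint},
\[
\tr\big(\cT_{m'}(A)-V'\big)\gamma\ge-\mu N-Cm'^3\mu^{-1/2}-CL^{9/4}m'^2 .
\]
For $\mu=m'^2N^{-2/3}$ the right side is at least $-Cm^{1/3}m'^2$. Dropping the repulsion, we conclude that
\[
E(A)\ge-Cm^{4/3}m'\ge-Cm^{4/3}b^2 .
\]
Dilating a fixed state shows that $E(0)\le0$. So \eqref{mainA} holds in this case as well.

\medskip\noindent
{\bf Step 3: Minimizing over the field.} For large $m$, \eqref{mainA} gives
\[
E(A)+\frac{m^2b^2}{8\pi}\ge E(0)-CZ^{3/2}L^2b+\frac{m^2b^2}{16\pi}\ge E(0)-Cm^{-2}Z^3L^4 .
\]
This is the second inequality in \eqref{mainB}. The first follows by taking $A=0$. \qed

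\section{Proof of Theorem~\ref{thm:gauge}}\label{sec:gauge}

The operator $\cT_m(A)$ is unitarily equivalent to $m^2\cT_1(\tilde A)$, where $\tilde A(y)=m^{-1}A(y/m)$ and $\|\nabla\times\tilde A\|_2^2=b^2/m$. Under this scaling a potential $\tilde W$ becomes $W(x)=m^2\tilde W(mx)$. It therefore suffices to treat $m=1$.

We have $\|A(\cdot+h)-A\|_2\le b|h|$ and, by the Sobolev inequality, $\|A(\cdot+h)-A\|_6\le Cb$. Interpolation gives the second of the two bounds
\begin{equation}\label{transl}
\|A(\cdot+h)-A\|_2\le b|h|,\qquad\|A(\cdot+h)-A\|_4\le Cb|h|^{1/4}.
\end{equation}

\subsection{A single vortex ring}

For $l=1,2,3$ define
\[
\zeta_l(x)=1+(ix_l-2)\max\{1-|x|^2,0\},\qquad w_l=\frac{\zeta_l}{|\zeta_l|},\qquad J_l={\rm Im}\,\frac{\nabla\zeta_l}{\zeta_l}.
\]
The Lipschitz function $\zeta_l$ equals $1$ outside the unit ball. It vanishes exactly on the circle $\mathcal C_l=\{x_l=0,\ |x|^2=1/2\}$, where the gradients of its real and imaginary parts are linearly independent. Hence $J_l$ is supported in the unit ball and $|J_l(x)|\le C/{\rm dist}(x,\mathcal C_l)$. In particular,
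\begin{equation}\label{weak}
|\{|J_l|>\lambda\}|\le C\min\{1,\lambda^{-2}\},\qquad\lambda>0,
\end{equation}
and $J_l\in L^1$. If the segment from $x$ to $x+h$ avoids $\mathcal C_l$, then
\begin{equation}\label{phase}
\overline{w_l(x)}\,w_l(x+h)=e^{i\varphi_l(x,h)},\qquad\varphi_l(x,h):=\int_0^1h\cdot J_l(x+th)\,dt .
\end{equation}

\begin{lemma}\label{lem:ring}
We have $\int J_l=-\pi^2e_l$, where $e_l$ is the $l$-th unit vector, and
\begin{equation}\label{ring}
\int\varphi_l(x,h)^2dx\le C|h|^2\log(1+1/|h|).
\end{equation}
\end{lemma}

\begin{proof}
The integral of $J_l$ along a line is the total change of $\arg\zeta_l$. On a line parallel to $e_l$ through the disc bounded by $\mathcal C_l$, the value of $\zeta_l$ starts at $1$, passes through the lower half-plane to the negative axis, and returns through the upper half-plane. The change is $-2\pi$. On almost every other line parallel to a coordinate axis, $\zeta_l$ avoids $(-\infty,0]$ and the change is zero. The disc has area $\pi/2$, which proves the first claim.

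On each of the sets $\{\pm x_l\ge0\}\setminus\mathcal C_l$ the function $\zeta_l$ takes its values in a closed half-plane with the origin removed. A segment splits into at most two pieces lying in such sets, so $|\varphi_l|\le2\pi$. Thus $\int\varphi_l^2dx\le2\pi|h|\|J_l\|_1$, which proves \eqref{ring} for $|h|\ge1/2$.

For $|h|<1/2$ write $\varphi_l=\varphi'+\varphi''$, where $\varphi'$ is the line integral of $J_l\one_{\{|J_l|\le1/|h|\}}$. Then $|\varphi'|\le1$ and $|\varphi''|\le2\pi+1$. By \eqref{weak},
\[
\int\varphi'^2\le|h|^2\int_{\{|J_l|\le1/|h|\}}|J_l|^2\le C|h|^2\log\frac1{|h|},\qquad
\int\varphi''^2\le C|h|\int_{\{|J_l|>1/|h|\}}|J_l|\le C|h|^2 .\qedhere
\]
\end{proof}

\subsection{A Poisson gas of rings}

\begin{lemma}\label{lem:gas}
Let $A$ be admissible and $n\ge1$. There is a random function $u$ with $|u|=1$ such that $\Gamma(x,y)=\E\,\overline{u(x)}u(y)$ satisfies, for almost all $(x,h)$,
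\begin{equation}\label{Gamma}
\big|\Gamma(x,x+h)-e^{ih\cdot A(x)}\big|\le F_h(x)+C2^{-n}b|h|^{3/2},
\end{equation}
where
\begin{equation}\label{Fh}
\|F_h\|_2\le Cb|h|^2\big(n+|\log|h||\big)^{3/2},\qquad\|F_h\|_4\le Cb|h|^{5/4}.
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1: Decomposition of the vector potential.} We use $\hat f(\xi)=\int e^{-i\xi\cdot x}f(x)dx$. Let $\mathbb J(\xi)$ be the matrix with columns $\hat J_l(\xi)$. It is continuous, and $\mathbb J(0)=-\pi^2I$ by Lemma~\ref{lem:ring}. So there is a universal $\xi_0>0$ such that $\|\mathbb J(\xi)^{-1}\|\le1$ for $|\xi|\le\xi_0$.

Since $A$ is admissible, $\hat A$ is a function with $\||\xi|\hat A\|_2=(2\pi)^{3/2}b$. For integers $j<n$ let $\hat A_j$ be its restriction to $\xi_0/2<2^j|\xi|\le\xi_0$, and let $\hat A_n$ be its restriction to $2^n|\xi|\le\xi_0$. Then $A-A_n=\sum_{j<n}A_j$ in $L^2$. With $b_j=\|\nabla\otimes A_j\|_2$ we have
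\[
\sum_{j<n}b_j^2\le b^2,\qquad\|A_j\|_2\le C2^jb_j\quad(j<n),\qquad\|\hat A_n\|_1\le C2^{-n/2}b .
\]
For $j\le n$ define $a_j=(a_{j,1},a_{j,2},a_{j,3})$ by $\hat a_j(\xi)=2^{-2j}\mathbb J(2^j\xi)^{-1}\hat A_j(\xi)$. These functions are real, because $\mathbb J(-\xi)=\overline{\mathbb J(\xi)}$, and
\begin{equation}\label{repr}
A_j(x)=\sum_l\int a_{j,l}(z)\,2^{-j}J_l\big(2^{-j}(x-z)\big)\,dz .
\end{equation}
By Plancherel's theorem and Bernstein's inequality,
\begin{equation}\label{abounds}
\|a_j\|_2\le C2^{-j}b_j,\quad\|a_j\|_4\le C2^{-7j/4}b\quad(j<n),\qquad\|a_n\|_\infty\le C2^{-5n/2}b .
\end{equation}

\noindent
{\bf Step 2: The random function.} Let $\Pi$ be the Poisson process on $\{j\in\mathbb Z:j\le n\}\times\{1,2,3\}\times\R^3$ with intensity $|a_{j,l}(z)|dz$, and set
\[
u(x)=\prod_{(j,l,z)\in\Pi}w_l\big(2^{-j}(x-z)\big)^{\sgn a_{j,l}(z)} .
\]
Only factors with $|x-z|<2^j$ differ from $1$. By \eqref{abounds} their expected number is at most $Cb\sum_{j\le n}2^{j/2}<\infty$. Hence, almost surely, the product is well defined for almost every $x$.

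A fixed segment almost surely avoids all the circles. So \eqref{phase} gives $\overline{u(x)}u(x+h)=e^{i\Theta}$, where
\[
\Theta=\sum_{(j,l,z)\in\Pi}\sgn a_{j,l}(z)\,\varphi_{j,l}(x-z),\qquad\varphi_{j,l}(y):=\varphi_l(2^{-j}y,2^{-j}h).
\]
We have $\|\varphi_{j,l}\|_1\le C2^{2j}|h|$. By \eqref{abounds} and Young's inequality, $\sum_{j,l}|a_{j,l}|*|\varphi_{j,l}|$ belongs to $L^2+L^\infty$ and is thus finite for almost every $x$. For such $x$, Campbell's formulas for the mean and variance of a Poisson sum \cite[Section 3.2]{Ki} apply. Together with \eqref{repr} they give, almost everywhere,
\[
\E\,\Theta=\sum_{j,l}(a_{j,l}*\varphi_{j,l})(x)=\int_0^1h\cdot A(x+th)\,dt,\qquad
\Var\Theta=\sum_{j,l}(|a_{j,l}|*\varphi_{j,l}^2)(x).
\]

\noindent
{\bf Step 3: The variance.} Taylor's formula gives $|\E e^{i\Theta}-e^{i\E\Theta}|\le\frac12\Var\Theta$. By \eqref{ring},
\[
\|\varphi_{j,l}^2\|_1\le C2^j|h|^2\log(1+2^j/|h|).
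\]
Since $\log(1+s)\le\sqrt s$, the terms with $j=n$ contribute at most $C2^{-n}b|h|^{3/2}$ to the variance. Hence \eqref{Gamma} holds with
\[
F_h(x)=\sum_{j<n}\sum_l(|a_{j,l}|*\varphi_{j,l}^2)(x)+|h|\int_0^1|A(x+th)-A(x)|\,dt .
\]
The last term obeys \eqref{Fh} by \eqref{transl}. By Young's inequality and \eqref{abounds}, the $L^2$ and $L^4$ norms of the sum are at most
\[
C|h|^2\sum_{j<n}b_j\log(1+2^j/|h|)\qquad\text{and}\qquad Cb|h|^2\sum_{j\in\mathbb Z}2^{-3j/4}\log(1+2^j/|h|),
\]
respectively. In the first expression we use the Cauchy-Schwarz inequality and $\sum_{j<n}\log^2(1+2^j/|h|)\le C(n+|\log|h||)^3$. The sum in the second is at most $C|h|^{-3/4}$. This proves \eqref{Fh}.
\end{proof}

\subsection{Comparison of heat kernels}

Below, $|\cdot|$ also denotes the operator norm of a $2\times2$ matrix.

\begin{lemma}\label{lem:heat}
There is a universal $c_0>0$ such that, if $b^2\le c_0$, then $e^{-tT(A)}$ has an integral kernel and
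\[
r_t(x):=\int\big|e^{-tT(A)}(x,x+h)-p_t(h)e^{ih\cdot A(x)}\big|\,dh
\]
satisfies $\|r_t\|_2\le Cb\,t\,e^{t/2}$ and $\|r_t\|_4\le Cb\,t^{5/8}e^{t/2}$.
\end{lemma}

\begin{proof}
We begin with $S=(-i\nabla+A)^2$. Let $\omega$ be Brownian motion with generator $\Delta$, started at $x$. Since $A\in L^2_{\rm loc}$ and $\nabla\cdot A=0$, the Feynman-Kac-It\^o formula \cite[Section 15]{Si} reads
\[
(e^{-tS}f)(x)=\E_x\Big[\exp\Big(i\int_0^tA(\omega_s)\cdot d\omega_s\Big)f(\omega_t)\Big].
\]
In particular $e^{-tS}$ has a kernel bounded in modulus by $p_t(x-y)$. Replacing $A(\omega_s)$ by $A(x)$ produces the kernel $p_t(h)e^{ih\cdot A(x)}$. By It\^o's isometry, the function $r_t$ for $S$ therefore satisfies
\[
r_t(x)^2\le\E_x\Big|\int_0^t\big(A(\omega_s)-A(x)\big)\cdot d\omega_s\Big|^2=2\int_0^t\!\!\int p_s(h)|A(x+h)-A(x)|^2dh\,ds .
\]
Taking the $L^1$ and $L^2$ norms in $x$ and using \eqref{transl}, we get $\|r_t\|_2^2\le Cb^2t^2$ and $\|r_t\|_4^2\le Cb^2t^{5/4}$.

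The Pauli operator is $S+\sigma\cdot B$. We expand its semigroup in the Dyson series around $e^{-tS}$. The modulus of the kernel of the $l$-th term, integrated over the second variable, is bounded by $v^{(l)}_t(x)$, where
\[
v_t^{(0)}=1,\qquad v_t^{(l)}=\int_0^te^{s\Delta}\big(|B|\,v_{t-s}^{(l-1)}\big)ds .
\]
We have $\|e^{s\Delta}|B|\|_\infty\le Cbs^{-3/4}$. Choose $c_0$ so small that $Cb\int_0^\infty e^{-s/2}s^{-3/4}ds\le1/2$. Induction then gives $v_t^{(l)}\le2^{-l}e^{t/2}$, and hence
\[
\sum_{l\ge1}v_t^{(l)}\le2e^{t/2}\int_0^te^{s\Delta}|B|\,ds .
\]
These bounds also justify the expansion: first truncate $B$ in the term $\sigma\cdot B$, then use dominated convergence. The lemma follows from $\|e^{s\Delta}|B|\|_2\le b$ and $\|e^{s\Delta}|B|\|_4\le Cbs^{-3/8}$.
\end{proof}

We can now prove Theorem~\ref{thm:gauge}. Take $u$ from Lemma~\ref{lem:gas}. By \eqref{subord} and Tonelli's theorem,
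\[
\E\langle uf,\cT_1uf\rangle-\langle f,\cT_1(A)f\rangle=\int\langle f,D_tf\rangle\,\nu(dt),
\]
where $D_t$ has the kernel $e^{-tT(A)}(x,y)-p_t(x-y)\Gamma(x,y)$. This kernel is hermitian, so
\[
|\langle f,D_tf\rangle|\le\int|f(x)|^2\int|D_t(x,y)|\,dy\,dx .
\]
By Lemmas~\ref{lem:gas} and~\ref{lem:heat},
\[
\int|D_t(x,y)|\,dy\le r_t(x)+\int p_t(h)\big(F_h(x)+C2^{-n}b|h|^{3/2}\big)dh .
\]
Integrating with respect to $\nu$ and using \eqref{moments}, we obtain \eqref{gauge} with
\[
W=\int r_t\,\nu(dt)+\int K(h)F_h\,dh .
\]
The functions $te^{t/2}$ and $t^{5/8}e^{t/2}$ are $\nu$-integrable. Thus \eqref{Wbounds} follows from Lemma~\ref{lem:heat}, \eqref{Fh} and \eqref{moments}. \qed

\section{The density bound}\label{sec:density}

In this section we prove Theorem~\ref{thm:density}.

\medskip\noindent
{\bf Step 1: Choice of the state.} Let $U=\min\{V+W,\kappa\}$. Let $H_N$ be the non-magnetic $N$-electron Hamiltonian with $U$ in place of $V$, and let $e_N$ be the bottom of its spectrum. Its form is closed on $H^{1/2}$. By monotone convergence we can fix $\kappa$ so large that $e_N\le\cE(W)+\eta/2$.

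With the same $U$ we have $e_N\le e_{N-1}$, where $e_0=0$. Indeed, take a compactly supported trial state of $N-1$ electrons and add a compactly supported orbital of small kinetic energy far away. The one-particle density matrices add, the additional repulsion is arbitrarily small, and $U\ge0$.

By the spectral theorem there is a state $\Psi$ in the domain of $H_N$ with
\begin{equation}\label{Weyl}
\|(H_N-e_N)\Psi\|\le\min\{\eta/2,Z^2/m\}.
\end{equation}
Since $U\le V+W$, it satisfies the required energy bound. Let $\gamma$ be its one-particle density matrix and $\rho=\rho_\gamma$.

\medskip\noindent
{\bf Step 2: Truncation.} Regard $\psi(x)=\sqrt N\,\Psi(x,\cdot)$ as a function on $\R^3$ with values in the Hilbert space $\C^2\otimes\bigwedge^{N-1}L^2(\R^3,\C^2)$. Then $|\psi|^2=\rho$. For $0<\tau\le m$ put
\[
\Omega_\tau=\{\rho>\tau^3\},\qquad g=\big(1-\tau^{3/2}\rho^{-1/2}\big)\one_{\Omega_\tau}.
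\]
Then $g\psi=\psi-\mathsf P\psi$, where $\mathsf P$ is the nearest point projection onto the closed ball of radius $\tau^{3/2}$. Convexity of the ball gives $\re\langle v-\mathsf Pv,\mathsf Pv-\mathsf Pv'\rangle\ge0$ for all vectors $v,v'$. Adding the same inequality with $v$ and $v'$ interchanged, we get
\[
|g\psi(x)-g\psi(y)|^2\le\re\big\langle g\psi(x)-g\psi(y),\psi(x)-\psi(y)\big\rangle .
\]
By \eqref{form} it follows that $g\psi\in H^{1/2}$ and
\begin{equation}\label{firm}
\tr\cT_m\,g\gamma g=\langle g\psi,\cT_mg\psi\rangle\le\re\langle g\psi,\cT_m\psi\rangle .
\end{equation}
The constant in \eqref{firm} is exactly $1$, and this is what allows the critical coupling.

We test \eqref{Weyl} with $\sum_jg(x_j)\Psi$, which lies in the form domain and has norm at most $N=Z$. By symmetry,
\begin{align*}
\frac{Z^3}m&\ge N\re\langle g(x_1)\Psi,(H_N-e_N)\Psi\rangle\\
&=\re\langle g\psi,\cT_m\psi\rangle-\int Ug\rho+N\Big\langle\Psi,g(x_1)\Big(H_{N-1}-e_N+\sum_{j\ge2}\frac1{|x_1-x_j|}\Big)\Psi\Big\rangle,
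\end{align*}
where $H_{N-1}$ acts on the electrons $2,\dots,N$. The last term is non-negative by Step 1. We now use \eqref{firm}, the bound $U\le V_c+V_o+W$, and $(g-g^2)\rho\le\tau^{3/2}\rho^{1/2}\one_{\Omega_\tau}$. This gives
\[
\tr(\cT_m-V_c)\,g\gamma g\le\int_{\Omega_\tau}\big(V_c\,\tau^{3/2}\rho^{1/2}+V_o\rho+W\rho\big)+\frac{Z^3}m .
\]
The operator $g\gamma g$ is a density matrix, and its density $g^2\rho$ is at least $\rho/4$ on $\Omega_{2\tau}$. Set $I(\tau)=\int_{\{\rho>\tau^3\}}G(\rho)$ for $\tau\ge0$. By \eqref{LT2} we have $I(0)<\infty$ and
\begin{equation}\label{level}
c\,I(2\tau)\le\int_{\Omega_\tau}\big(V_c\,\tau^{3/2}\rho^{1/2}+V_o\rho+W\rho\big)+C\frac{Z^3}m .
\end{equation}

\medskip\noindent
{\bf Step 3: A recursive inequality.} For $0<\epsilon<1$, $v\ge0$ and $\rho>\tau^3$ we claim that
\begin{align}
v\rho&\le\epsilon G(\rho)+\epsilon^{-3/2}v^{5/2}\one_{\{v>\epsilon\tau^2\}}+\epsilon^{-3}m^{-3}v^4,\label{Y1}\\
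v\,\tau^{3/2}\rho^{1/2}&\le\epsilon G(\rho)+\epsilon^{-3/2}v^{5/2}\one_{\{v>\epsilon\tau^2\}}.\label{Y2}
\end{align}
Note that $G(\rho)\ge\tau\rho^{4/3}$, because $\tau\le m$. If $v\rho>\epsilon G(\rho)$, then $v>\epsilon\tau^2$ and $\rho\le\max\{(v/\epsilon)^{3/2},(v/\epsilon m)^3\}$. This proves \eqref{Y1}. If the left side of \eqref{Y2} exceeds $\epsilon G(\rho)$, then $v>\epsilon\tau^{-1/2}\rho^{5/6}>\epsilon\tau^2$. That side is then at most $\epsilon^{-3/5}v^{8/5}\tau^{9/5}\le\epsilon^{-3/2}v^{5/2}$, which proves \eqref{Y2}.

Insert \eqref{Y1} for $V_o$ and $W$, and \eqref{Y2} for $V_c$, into \eqref{level}. We fix $\epsilon$ small, depending only on $M$, and use \eqref{Vint}. The result is, for $0<\tau\le m$,
\begin{equation}\label{rec}
I(2\tau)\le\frac18I(\tau)+CQ(\tau),\qquad Q(\tau):=\frac{Z^3}\tau+\int_{\{W>\epsilon\tau^2\}}W^{5/2}+m^{-3}\int W^4 .
\end{equation}

\medskip\noindent
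{\bf Step 4: Integration over the levels.} Let $\tau_0=Z^{2/3}$. For small $\alpha$ we have $1\le\tau_0\le m$. Outside $\Omega_{2\tau_0}$ we have $G(\rho)\le4\tau_0^2\rho$, so $I(0)\le I(2\tau_0)+4Z^{7/3}$. As $Z^{7/3}\le Q(\tau_0)$, \eqref{rec} implies
\[
\int G(\rho)=I(0)\le CQ(\tau_0).
\]
For $W=0$ this is the last claim of the theorem. Next, by Fubini's theorem,
\[
X:=\int_0^mI(\tau)\,d\tau=\int G(\rho)\min\{\rho^{1/3},m\}=\int\min\{\rho^2,m^2\rho^{4/3}\},
\]
and $X\le mI(0)<\infty$. Using \eqref{rec} once more,
\[
X\le2\tau_0I(0)+2\int_{\tau_0}^mI(2\tau)\,d\tau\le\frac14X+C\tau_0Q(\tau_0)+C\int_{\tau_0}^mQ(\tau)\,d\tau .
\]
On $\{W>\epsilon\tau^2\}$ we have $\tau<(W/\epsilon)^{1/2}$. Hence the last two terms are at most $CY$, and \eqref{dens} follows. \qed

\section{The exchange term}

In this section we prove Theorem~\ref{thm:dirac}. We need a variant of the correlation estimate of Graf and Solovej \cite{GS}, and we give a direct proof. For a one-body operator $X$ write $d\Gamma(X)=\sum_jX_j$.

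\begin{lemma}[Number fluctuations]\label{lem:var}
Let $\Psi$ be a state with one-particle density matrix $\gamma$. Let $X$ be an orthogonal projection, let $0\le P\le1$ be trace class, and put
\[
Q=1-P,\qquad n=\tr X(\gamma+P),\qquad\delta=\tr XQ\gamma Q .
\]
Then
\[
\Var_\Psi d\Gamma(X)-\tr X\gamma\ge-\tr XPXP-C\big(n\delta^{1/4}+\sqrt{n\delta}+\delta\big).
\]
\end{lemma}

\begin{proof}
The left side is at least $-n$, so we may assume $\delta\le1$. Here $\|\cdot\|_2$ denotes the Hilbert-Schmidt norm. Note that $\delta=\|XQ\gamma^{1/2}\|_2^2$, and set $s=\|Q^{1/2}X\gamma^{1/2}\|_2^2\le n$.

Let $Y=d\Gamma(QXP)$. With an orthonormal basis $(f_i)$ of the range of $X$ and the fermionic creation and annihilation operators, $Y^*=\sum_ia^*(Pf_i)a(Qf_i)$. Thus
\[
\|Y^*\Psi\|\le\sum_i\|Pf_i\|\,\|a(Qf_i)\Psi\|\le\sqrt{n\delta}.
\]
Since $d\Gamma$ preserves commutators and $Q^2\le Q$,
\[
\|Y\Psi\|^2-\|Y^*\Psi\|^2=\tr\gamma\,(PXQ^2XP-QXP^2XQ)\le\|Q^{1/2}X(1-Q)\gamma^{1/2}\|_2^2\le(\sqrt s+\sqrt\delta)^2 .
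\]
Hence $\Phi=(Y-Y^*)\Psi$ satisfies $\|\Phi\|\le\sqrt s+\sqrt\delta+2\sqrt{n\delta}$. For $\Phi'=(d\Gamma(X)-\tr X\gamma)\Psi$ we have
\[
\re\langle\Phi',\Phi\rangle=\re\langle\Psi,[d\Gamma(X),Y]\Psi\rangle=s-\re\tr\gamma\,(XQXQ+QXPX)\ge s-2\sqrt{n\delta}.
\]
It follows that
\[
\Var_\Psi d\Gamma(X)=\|\Phi'\|^2\ge2\re\langle\Phi',\Phi\rangle-\|\Phi\|^2\ge s-C\big(n\sqrt\delta+\sqrt{n\delta}+\delta\big).
\]
Finally, inserting $1=P+Q$,
\[
\tr X\gamma-s=\|P^{1/2}X(P+Q)\gamma^{1/2}\|_2^2\le\big((\tr XPXP)^{1/2}+\sqrt\delta\big)^2\le\tr XPXP+2\sqrt{n\delta}+\delta .
\]
Since $\sqrt\delta\le\delta^{1/4}$, the lemma follows.
\end{proof}

Put the nucleus at the origin, and let
\[
e(q,p)=\tfrac12p^2-V^\TF(q),\qquad\cF=\{e<0\},\qquad d\Omega=2(2\pi)^{-3}dq\,dp .
\]
We use the following facts of Thomas-Fermi theory \cite{L1}:
\begin{gather*}
\rho^\TF=(3\pi^2)^{-1}(2V^\TF)^{3/2},\qquad0<V^\TF\le\min\{Z|x|^{-1},C|x|^{-4}\},\\
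\Omega(\cF)=\int\rho^\TF=Z,\qquad Z^{7/3}E^\TF=\int[e]_-\,d\Omega-D(\rho^\TF).
\end{gather*}

\medskip\noindent
{\bf Step 1: A priori bounds.} Take $\Psi$ from Theorem~\ref{thm:density} with $W=0$ and $\eta=1$. Let $\gamma$ be its density matrix and $\rho$ its density. Write $\rho=\rho_1+\rho_2$ with $\rho_1=\rho\one_{\{\rho\le m^3\}}$. From $\int G(\rho)\le CZ^{7/3}$, $m\ge Z$ and $\int\rho=Z$ we get
\begin{equation}\label{apriori}
\int\rho_1^{5/3}\le CZ^{7/3},\qquad\int\rho_2^{4/3}\le CZ^{4/3},\qquad\int\rho^{4/3}\le CZ^{5/3}.
\end{equation}
Let $\mathcal I=\langle\Psi,\sum_{i<j}|x_i-x_j|^{-1}\Psi\rangle-D(\rho)$. Then
\[
E(0)+1\ge\langle\Psi,H(0)\Psi\rangle=\tr(\cT_m-V^\TF)\gamma-D(\rho^\TF)+D(\rho-\rho^\TF)+\mathcal I .
\]
Since $D\ge0$, it suffices to prove
\begin{equation}\label{goal}
\mathcal I\ge-c_DZ^{5/3}-CZ^{5/3-1/140}.
\end{equation}
The Lieb-Oxford inequality \cite{LO} states that $\mathcal I\ge-1.68\int\rho^{4/3}$. Together with \eqref{apriori} and Theorem~\ref{thm:known}(i), it gives
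\begin{equation}\label{onebody}
\tr(\cT_m-V^\TF)\gamma\le\int[e]_-\,d\Omega+CZ^2 .
\end{equation}

\medskip\noindent
{\bf Step 2: The Fermi sea is almost full.} Let $r=Z^{-1/2}$. Choose $\chi^2+\tilde\chi^2=1$ with $\chi=0$ for $|x|\le r$, $\chi=1$ for $|x|\ge2r$, and gradients bounded by $C/r$. The error in \eqref{IMS} contributes at most $CZr^{-2}=CZ^2$. By \eqref{LT1} with $U=V_o\one_{\{|x|\le2r\}}$,
\[
\tr(\cT_m-V^\TF)\tilde\chi\gamma\tilde\chi\ge-C(Z^2+Z^{5/2}r^{1/2})\ge-CZ^{9/4}.
\]
So \eqref{onebody} holds for $\chi\gamma\chi$ with the error $CZ^{9/4}$.

We use coherent states as in \cite{L1}. Let $g$ be smooth, real, radial and supported in $\{|x|\le r/2\}$, with $\|g\|_2=1$ and $\|\nabla g\|_2\le C/r$. Let $\pi_{q,p}$ be the projection onto $e^{ip\cdot x}g(x-q)\otimes\C^2$, and put
\[
f(q,p)=\tfrac12\tr\pi_{q,p}\,\chi\gamma\chi .
\]
Then $0\le f\le1$, and $f=0$ for $|q|\le r/2$. The symbol $t(p)$ of $\cT_m$ has Hessian at most $1$. Hence $\int t f\,d\Omega\le\tr\cT_m\chi\gamma\chi+CZ^2$. Since $V^\TF$ is subharmonic away from the origin, $V^\TF*g^2\ge V^\TF$ on the support of $\chi$. Therefore
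\begin{equation}\label{husimi}
\int\big(t(p)-V^\TF(q)\big)f\,d\Omega\le\int[e]_-\,d\Omega+CZ^{9/4}.
\end{equation}
For $|q|\ge r/2$ we have $V^\TF(q)\le m^2$. The identity $p^2=2t+t^2/m^2$ then shows that
\[
t(p)-V^\TF(q)\ge[e]_--Cm^{-2}V^\TF(q)^2\,\one_{\{p^2\le3V^\TF(q)\}} .
\]
The last term integrates over $|q|\ge r/2$ to at most $Cm^{-2}Z^{7/2}r^{-1/2}\le CZ^{7/4}$. So \eqref{husimi} implies $\int_\cF|e|(1-f)\,d\Omega\le CZ^{9/4}$. Moreover,
\[
\Omega(\{-\mu<e<0\})\le C\int\min\{|q|^{-6},\mu|q|^{-2}\}\,dq\le C\mu^{3/4}.
\]
Choosing $\mu=Z^{9/7}$, we obtain $\int_\cF(1-f)\,d\Omega\le CZ^{27/28}$.

Define $P=\frac12\int_\cF\chi\,\pi_{q,p}\,\chi\,d\Omega$ and $Q=1-P$. Then $0\le P\le1$ and $\rho_P\le\rho^\TF*g^2$. Since $\tr\gamma=Z=\Omega(\cF)$,
\begin{equation}\label{holes}
\tr Q\gamma Q\le\tr\gamma Q=\int_\cF(1-f)\,d\Omega\le CZ^{27/28}.
\end{equation}
The operator $P$ is the identity in the spin variable times the kernel
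\[
P(x,y)=\chi(x)\chi(y)\int g(x-q)g(y-q)\Pi_q(x-y)\,dq,\qquad\Pi_q(h)=\int_{p^2<2V^\TF(q)}e^{ip\cdot h}\frac{dp}{(2\pi)^3}.
\]
By the Cauchy-Schwarz inequality, $|P(x,y)|^2\le\int g(x-q)^2|\Pi_q(x-y)|^2dq$. The exchange integral of the free Fermi gas is $\int|\Pi_q(h)|^2|h|^{-1}dh=(2V^\TF(q))^2/4\pi^3$. Hence
\begin{equation}\label{exP}
\iint\frac{|P(x,y)|^2}{|x-y|}\,dxdy\le c_DZ^{5/3}.
\end{equation}

\medskip\noindent
{\bf Step 3: Decomposition of the repulsion.} Let $X=X_{z,R}$ be the indicator function of the ball with center $z$ and radius $R$. The formula of Fefferman and de la Llave \cite{FL},
\[
\frac1{|x-y|}=\frac1\pi\int_0^\infty\frac{dR}{R^5}\int X_{z,R}(x)X_{z,R}(y)\,dz,
\]
gives
\[
\mathcal I=\frac1{2\pi}\int_0^\infty\frac{dR}{R^5}\int\big(\Var_\Psi d\Gamma(X)-\tr X\gamma\big)\,dz .
\]
We split this integral at $R_*=Z^{-2/3-1/140}$.

For $R\ge R_*$ we apply Lemma~\ref{lem:var}. By \eqref{exP}, the term $-\tr XPXP$ contributes at least $-c_DZ^{5/3}$. As functions of $z$, the quantities $n$ and $\delta$ satisfy
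\[
\|n\|_1\le CR^3Z,\qquad\|n\|_{4/3}\le CR^3Z^{5/4},\qquad\|\delta\|_1\le CR^3Z^{27/28},
\]
by \eqref{apriori} and \eqref{holes}. By H\"older's inequality the error terms contribute at most
\[
C\int_{R_*}^\infty\big(R^{15/4}Z^{3/2-1/112}+R^3Z^{1-1/56}\big)\frac{dR}{R^5}\le CZ^{5/3-1/140}.
\]

For $R<R_*$ we use that the variance is non-negative and that $d\Gamma(X)^2\ge d\Gamma(X)$. With $n_i=\int X\rho_i$, this gives
\[
\tr X\gamma-\Var_\Psi d\Gamma(X)\le\min\{n_1+n_2,(n_1+n_2)^2\}\le4n_1^{5/3}+4\min\{n_2,n_2^2\}.
\]
By \eqref{apriori}, $\int n_1^{5/3}dz\le CR^5Z^{7/3}$. So the first term contributes at most $CR_*Z^{7/3}=CZ^{5/3-1/140}$. For the second, $n_2\le CR^3\rho_2^*(z)$, where $\rho_2^*$ is the Hardy-Littlewood maximal function. Integrating first over $R$ and using the maximal inequality, we bound its contribution by
\[
C\int(\rho_2^*)^{4/3}\le C\int\rho_2^{4/3}\le CZ^{4/3}.
\]
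This proves \eqref{goal} and Theorem~\ref{thm:dirac}. \qed

\section{Proof of the Lieb-Thirring inequality with critical cores}\label{sec:LT}

\begin{proof}[Proof of Lemma~\ref{lem:LT}]
By scaling we may take $m=1$. Write $p=-i\nabla$. For $U\ge0$, the Daubechies inequality \cite{Dau} and the Hardy-Lieb-Thirring inequality \cite{FLS} state that
\begin{equation}\label{cited}
\tr[\cT_1-U]_-\ge-C\int\big(U^{5/2}+U^4\big),\qquad\tr\Big[|p|-\frac2{\pi|x|}-U\Big]_-\ge-C\int U^4 .
\end{equation}

Suppose first that $Z\le1/20$. Let $v=|x|^{-1}\one_{\{|x|<1\}}$. We have $\cT_1^{-1}\le|p|^{-1}+2|p|^{-2}$ and $v\le\min\{|x|^{-1},|x|^{-2}\}$. The inequalities of Kato and Hardy therefore give $\|v^{1/2}\cT_1^{-1}v^{1/2}\|\le\pi/2+8<10$. Hence $V_c\le10Z\,\cT_1\le\frac12\cT_1$, and \eqref{LT1} follows from the first bound in \eqref{cited}.

Now let $Z>1/20$, so that additive constants can be absorbed in $CZ^3$. By \eqref{hyp} there is a partition of unity $\sum_{k=0}^M\chi_k^2=1$ with bounded gradients such that, for $k\ge1$, $\chi_k$ equals $1$ on $\{|x-R_k|\le1\}$ and is supported in $B_k=\{|x-R_k|<2\}$. The error $\Xi$ in \eqref{IMS} is bounded in $L^1\cap L^\infty$. Since $\cT_1\ge|p|-1$,
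\[
\cT_1-V_c-U\ge\chi_0(\cT_1-\Xi-U)\chi_0+\sum_{k=1}^M\chi_k\Big(|p|-\frac2{\pi|x-R_k|}-\one_{B_k}-\Xi-U\Big)\chi_k .
\]
Applying \eqref{cited} to each term proves \eqref{LT1}.

For \eqref{LT2} write $\rho=\rho_\gamma$ and take $U=\epsilon\,\rho^{-1}G(\rho)\one_{\{0<\rho\le\kappa\}}$ with $\epsilon<1$. Then $U^{5/2}+U^4\le2\epsilon^{5/2}G(\rho)\one_{\{\rho\le\kappa\}}$, so \eqref{LT1} gives
\[
\tr(\cT_1-V_c)\gamma\ge(\epsilon-C\epsilon^{5/2})\int_{\{\rho\le\kappa\}}G(\rho)-CZ^3 .
\]
It remains to fix $\epsilon$ small and let $\kappa\to\infty$.
\end{proof}

\end{document}
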